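\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{de}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[theo]{Remark}
\newtheorem{ex}[theo]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\PSL}{\mathrm{PSL}_2(\mathbb{C})}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\sm}{\smallsetminus}

\title{The Morgan--Shalen boundary in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The space of discrete faithful representations of a finitely generated Kleinian group $\Gamma$ in $\PSL$ is compactified by small actions of $\Gamma$ on $\R$-trees. We determine exactly which actions occur, for every torsion-free $\Gamma$. There are two obstructions: a metric condition on the fixed sets of abelian subgroups, and a topological condition on finitely many elements of $\Gamma$. In particular, the boundary of Schottky space lies strictly between the closure of outer space and the space of all small actions of a free group. We also show that simplicial trees are dense in the boundary, and that elements which are close enough to being parabolic can be represented by disjoint simple curves on the boundary of a $3$-manifold.
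\end{abstract}

\section*{Introduction}

Let $\Gamma$ be a finitely generated, torsion-free, nonabelian Kleinian group, and let $AH(\Gamma)$ be the space of conjugacy classes of discrete faithful representations of $\Gamma$ in $\PSL$. We assume that $\Gamma$ has infinite covolume, since $AH(\Gamma)$ is finite otherwise. Morgan and Shalen compactified this space by means of translation lengths \cite{MS84}, and Bestvina \cite{Bes88} and Paulin \cite{Pau88} gave a geometric account of their construction. Denote by $\ell$ the translation length in $\Hy^3$. A minimal action of $\Gamma$ on an $\R$-tree $T$ is a \emph{limit tree} if there are discrete faithful representations $\rho_n$ and numbers $\lambda_n\to+\infty$ such that
\[
\frac{\ell(\rho_n(g))}{\lambda_n}\longrightarrow \|g\|_T:=\inf_{x\in T}d(x,gx)\qquad\text{for all }g\in\Gamma .
\]
The \emph{Morgan--Shalen boundary} $\partial AH(\Gamma)$ is the set of homothety classes of limit trees. Limit trees are \emph{small}, which here means that their arc stabilizers are abelian.

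The converse problem is to decide which small actions are limits. It has been solved in two neighbouring settings. Skora proved that every small action of a closed surface group is dual to a measured lamination, and so lies in Thurston's boundary of Teichm\"uller space \cite{Sko96}. Cohen and Lustig \cite{CL95} and Bestvina and Feighn \cite{BF94} proved that the closure $\overline{CV_N}$ of outer space consists of the \emph{very small} actions of the free group $F_N$. In dimension three, Morgan and Shalen related small actions to measured laminations in the characteristic submanifold when the boundary is incompressible \cite{MS88}. Ohshika pointed out that a limit tree need not be dual to a lamination in the given manifold \cite{Ohs09}, see also \cite{Ohs16}. To our knowledge, no general description of $\partial AH(\Gamma)$ was available, even for Schottky groups. We give one for all $\Gamma$.

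We denote by $\Nb_R(I)$ the closed $R$-neighbourhood of a subset $I\subseteq T$. Segments may be reduced to points.

\begin{de}\label{de-tubular}
A minimal small $\Gamma$-tree $T$ is \emph{tubular} if every subgroup isomorphic to $\Z^2$ fixes a point, and if for every maximal abelian subgroup $A$ that fixes a point, there are an infinite cyclic subgroup $B\le A$, a compact segment $I\subseteq T$ and real numbers $0\le R_0\le R$ such that
\[
\Fix(g)=\Nb_R(I)\ \text{ for } g\in B\sm\{1\},\qquad \Fix(g)=\Nb_{R_0}(I)\ \text{ for } g\in A\sm B,
\]
where
\begin{itemize}
\item if $A$ is cyclic, then $R_0=0$, and
\item if $A$ has rank two, then $I$ is a point and $B$ is a direct factor of $A$.
\end{itemize}
Such a subgroup $A$ is \emph{thick} if it is cyclic, and $\Nb_R(I)$ is not a segment fixed pointwise by $A$. A generator of $B$ is then called a \emph{thick element} of $T$.
\end{de}

If $A$ is thick, then $R>0$ and $B$ is the pointwise stabilizer of $\Nb_R(I)$. We will see that a tubular tree has finitely many thick elements up to conjugacy and inversion, and we always count them in this way. A compact orientable $3$-manifold is \emph{hyperbolizable} if its interior has a complete hyperbolic metric.

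\begin{theo}\label{main}
For every minimal $\Gamma$-tree $T$, the following are equivalent.
\begin{itemize}
\item The tree $T$ is a limit tree.
\item The tree $T$ is tubular, and there are a hyperbolizable $3$-manifold $M$ and an identification $\pi_1(M)\cong\Gamma$ for which the thick elements of $T$ are represented by pairwise disjoint simple closed curves in $\partial M$.
\end{itemize}
\end{theo}

Neither condition can be dropped. For a book of $I$-bundles with $k\ge 4$ pages, weighting the $k$ annuli along the binding gives a $(k-1)$-simplex of small actions, in which the limit trees only form a $2$-dimensional subset (Example \ref{ex-book}). So the analogue of Skora's theorem fails in dimension three, even when the boundary is incompressible. There is also a tubular $F_4$-tree which is not a limit tree, because a Baumslag--Solitar group does not embed in a $3$-manifold group (Example \ref{ex-BS}). For free groups, the theorem reads as follows.

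\begin{cor}\label{schottky}
Let $N\ge 2$. The boundary of the space of Schottky representations of $F_N$ consists of the tubular trees whose thick elements are represented by disjoint simple closed curves on the boundary of a handlebody with fundamental group $F_N$. It strictly contains $\overline{CV_N}$, and it is strictly contained in the space of small actions.
\end{cor}

The metric condition comes from the shape of Margulis tubes and cusps. The same computation shows that thick elements become almost parabolic along the sequence $\rho_n$, and we have to turn this into topological information. Let $b_1,\dots,b_m$ generate pairwise nonconjugate maximal abelian subgroups of $\Gamma$. We say that $(\Gamma;b_1,\dots,b_m)$ is \emph{pared} if $\Gamma$ is the fundamental group of a compact orientable irreducible $3$-manifold whose boundary contains disjoint incompressible annuli and tori representing the subgroups $\langle b_i\rangle$ and all maximal abelian subgroups of rank two, up to conjugacy.

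\begin{theo}\label{parabolic}
Let $b_1,\dots,b_m$ be as above. There is $\epsilon>0$ with the following property. If a discrete faithful representation $\rho$ of $\Gamma$ satisfies $|\tr^2\rho(b_i)-4|<\epsilon$ for all $i$, then $(\Gamma;b_1,\dots,b_m)$ is pared.
\end{theo}

This is related to the unknotting theorems for short geodesics of Otal, Souto and Breslin, see \cite{Bre11}. Our proof is a relative version of the area argument by which Agol and Liu, after Cooper and M.~E.~White, push a $2$-complex off a deep tube \cite[Section 3]{AL12}.

In the other direction, we first realize simplicial trees. We drill the thick subgroups, and fill them back along long slopes, as Anderson and Canary did for books of $I$-bundles \cite{AC96}. The powers of the core of a new tube are then coarsely dense in the boundary of this tube. Twisting by these powers therefore puts the adjacent subgroups wherever we need them. Away from the tubes we use Dehn twists, in the manner of \cite{CL95}. The general case is reduced to the simplicial one by the next result, which rests on Guirardel's approximation techniques \cite{Gui98}. Together with Theorem \ref{main}, it shows that simplicial trees are dense in $\partial AH(\Gamma)$.

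\begin{theo}\label{approx}
Every tubular tree is a limit of simplicial tubular trees having the same thick elements.
\end{theo}

Section \ref{sec-background} contains background material and a finiteness result for small trees. In Section \ref{sec-tubular}, we show that limit trees are tubular, reformulate the topological condition, and give examples. Theorem \ref{parabolic} is proved in Section \ref{sec-parabolic}. We realize simplicial trees in Section \ref{sec-simplicial}, prove Theorem \ref{approx} in Section \ref{sec-approx}, and conclude in Section \ref{sec-end}.

\section{Kleinian groups and $\R$-trees}\label{sec-background}

\subsection{Limit trees}

We will use the following standard facts, for which we refer to \cite{Kap01}. Finitely generated subgroups of $\Gamma$ are finitely presented, and $\chi(\Gamma)<0$. Maximal abelian subgroups are malnormal and isomorphic to $\Z$ or $\Z^2$, and those of rank two form finitely many conjugacy classes. In a torsion-free Kleinian group, two nontrivial elements with a common fixed point at infinity commute. Notice that our assumptions on $\Gamma$ pass to its finitely generated nonabelian subgroups.

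A \emph{$\Gamma$-tree} is an $\R$-tree with an isometric action of $\Gamma$. It is \emph{minimal} if it is not a point and has no proper invariant subtree. In a minimal tree $T$, every \emph{direction}, i.e. every component of the complement of a point, meets every orbit. There is also a finite subtree such that every arc is covered by finitely many of its translates. \emph{Arcs} are nondegenerate segments, and their stabilizers are understood pointwise. Convergence of trees means pointwise convergence of their length functions. By a diagonal argument, a minimal tree which is a limit of limit trees is a limit tree.

We fix a nonprincipal ultrafilter $\omega$ on $\mathbb{N}$. The next statement also uses the fact that a minimal small tree is determined by its length function \cite{CM87}.

\begin{theo}[Morgan--Shalen \cite{MS84}, Bestvina \cite{Bes88}, Paulin \cite{Pau88}]\label{BP}
Let $T$ be a limit tree, associated to $(\rho_n,\lambda_n)$. Then $T$ is small. For suitable points $o_n\in\Hy^3$, the group $\Gamma$ acts on the $\R$-tree $T_\omega:=\lim_\omega(\Hy^3,d/\lambda_n,o_n)$, and the minimal subtree of $T_\omega$ is equivariantly isometric to $T$.
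\end{theo}

\subsection{Arcs with nontrivial stabilizer}

Let $T$ be a minimal small $\Gamma$-tree. A \emph{vertex} of $T$ is a branch point, or a point whose two directions are exchanged by an element of $\Gamma$. There are countably many vertices, and every direction contains one, because $T$ is not a line. An \emph{edge} is the closure of a maximal open arc containing no vertex. An element that preserves an edge, or fixes an arc in it, fixes the whole edge.

For free groups, the next proposition follows from \cite{GL95,Lev94}. See \cite{Fio26} for related consequences of accessibility when arc stabilizers are closed under taking roots, which is not the case here.

\begin{prop}\label{edges}
Let $T$ be a minimal small $\Gamma$-tree in which every subgroup isomorphic to $\Z^2$ fixes a point. Assume that each maximal abelian subgroup has at most one nontrivial proper subgroup which is an arc stabilizer. Then $T$ has finitely many orbits of edges with nontrivial stabilizer, and every arc with nontrivial stabilizer is covered by finitely many of these edges.
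\end{prop}

\begin{proof}
Call $x\in T$ \emph{regular} if $x$ is not a vertex, lies in the interior of an arc with nontrivial stabilizer, and has an orbit that meets every arc in a finite set.

Let $J$ be an arc whose stabilizer is a nontrivial subgroup of a maximal abelian subgroup $A$. We claim that almost every point of $J$ is regular. The group $A$ fixes a point $p$. After cutting $J$ in two, we may assume that $d(p,\cdot)$ is injective on $J$. If $gJ\cap hJ$ is an arc, then $g^{-1}h\in A$ by smallness and malnormality, so $g^{-1}$ and $h^{-1}$ agree on this arc. Thus $gx\mapsto x$ is a well-defined map $\Gamma J\to J$ outside a countable set, and it is isometric on each of countably many Borel pieces. For every finite subtree $K$ we get
\[
\int_J\#(\Gamma x\cap K)\,dx\le \mathrm{length}(K).
\]
The claim follows by choosing $K$ so that every arc is covered by finitely many translates of $K$.

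Say that two regular points are equivalent if there is no vertex between them. The classes are bounded. A regular point $x$ is not equivalent to a translate $gx\ne x$: otherwise $g$ would preserve a bounded set, so it would be elliptic, and the midpoint of $[x,gx]$ would be a vertex. We now bound the number of orbits of classes.

Let $X$ be a finite union of orbits of regular points, no two points of which are equivalent. The components of $T\sm X$ are the vertices of a minimal simplicial tree $S_X$ whose edges are the points of $X$. Its edge stabilizers are nontrivial arc stabilizers of $T$. At a vertex of valence two in $S_X$, the two edges are exchanged by an element of $\Gamma$. So if a vertex of valence two in the graph of groups $S_X/\Gamma$ has the same group as an incident edge $e$, then the group of the other incident edge $e'$ is strictly smaller. By assumption, the group of $e$ is then maximal abelian, and the group of $e'$ is not. Collapsing all such edges $e$ leaves at least a third of the edges, and gives a reduced splitting over abelian groups. Bestvina and Feighn's accessibility theorem \cite{BF91} bounds the number of edges of such a splitting in terms of $\Gamma$.

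So there are finitely many orbits of classes. In particular, only countably many classes are single points, and each of the others lies in an edge with nontrivial stabilizer. These edges cover almost all of $J$. Their lengths are bounded below, so finitely many of them cover $J$.
\end{proof}

Let $T$ be as in Proposition \ref{edges}; this applies to tubular trees. The \emph{cylinder} of an elliptic maximal abelian subgroup $A$ is the subtree $C_A:=\bigcup_{g\in A\sm\{1\}}\Fix(g)$. The cylinders of two distinct subgroups meet in at most one point. If $C_A$ is nondegenerate, then its setwise stabilizer is $A$, and it is a union of finitely many $A$-orbits of edges. Hence $C_A$ is bounded, and $\Fix(A)$ is a finite tree.

\subsection{Compact cores and Dehn filling}

\begin{lemma}\label{core}
Let $X$ be an orientable irreducible $3$-manifold, possibly noncompact, and let $P\subseteq\partial X$ be a disjoint union of incompressible tori and (possibly open) annuli. Let $b_1,\dots,b_m$ generate pairwise nonconjugate maximal abelian subgroups of $\Gamma$. Assume that $\Gamma$ embeds in $\pi_1(X)$ so that each $b_i$, and each subgroup of $\Gamma$ isomorphic to $\Z^2$, is conjugate into the group of a component of $P$. Then $(\Gamma;b_1,\dots,b_m)$ is pared.
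\end{lemma}

\begin{proof}
The cover of $X$ with group $\Gamma$ is irreducible \cite{MSY82}. By maximality, each $\langle b_i\rangle$ and each maximal abelian subgroup of rank two is, up to conjugacy, the group of a component of the preimage of $P$. Nonconjugate subgroups give distinct components. Choose a compact core in each of these finitely many annuli and tori. By McCullough's relative core theorem \cite{McC86}, the cover has a compact core whose boundary contains these surfaces. We conclude by adding the balls bounded by its spherical boundary components.
\end{proof}

We state Thurston's hyperbolization theorem (see \cite{Kap01}) together with the geometrically finite version of his Dehn filling theorem.

\begin{theo}[Thurston; Bonahon--Otal \cite{BO88}, Comar, Bromberg; see {\cite[Theorem 10.1]{ACM00}} and {\cite[Section 7]{Bro00}}]\label{filling}
Let $\widehat M$ be a compact orientable irreducible $3$-manifold with $\chi(\widehat M)<0$, in which every subgroup isomorphic to $\Z^2$ is conjugate into a boundary torus. Its interior has a geometrically finite hyperbolic structure without rank one cusps, with holonomy $\widehat\beta_\infty$.

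Choose some of the boundary tori, and on each of them a sequence of slopes $s_n$ leaving every finite set. For large $n$, the filled manifold has a geometrically finite hyperbolic structure without rank one cusps, and the induced representations $\widehat\beta_n$ of $\pi_1(\widehat M)$ can be chosen to converge to $\widehat\beta_\infty$. The group $\widehat A$ of a filled torus is mapped to a loxodromic group, whose complex lengths are given by homomorphisms $w_n:\widehat A\to\C$ satisfying $w_n\to 0$ and the Dehn surgery equation $w_n(s_n)=2\pi i$.
\end{theo}

\section{Tubular trees}\label{sec-tubular}

\subsection{Limit trees are tubular.}

\begin{prop}\label{limit-tubular}
Let $T$ be a limit tree, associated to $(\rho_n,\lambda_n)$. Then $T$ is tubular, and $\lim_\omega\tr^2\rho_n(b)=4$ for every thick element $b$.
\end{prop}

\begin{proof}
Subgroups isomorphic to $\Z^2$ are parabolic for all $\rho_n$, so they are elliptic in $T$. Let $A$ be a maximal abelian subgroup which is elliptic in $T$. We first describe the fixed sets of its elements in $T_\omega$. We write $x=(x_n)$ for points of $T_\omega$.

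\medskip
\noindent\textit{Case 1}: The group $\rho_n(A)$ is parabolic for $\omega$-almost every $n$.

Use upper half-space coordinates in which $o_n$ has height $1$ and $A$ acts through a group of translations $t_n:A\to\C$. A point of height $y$ is moved by $g$ a distance $d$ given by $2\sinh(d/2)=|t_n(g)|/y$. So the fixed set of $g$ is $\{h\le r(g)\}$, where
\[
h(x):=-\lim_\omega\frac{\log \mathrm{height}(x_n)}{\lambda_n},\qquad r(g):=-\lim_\omega\frac{\log|t_n(g)|}{\lambda_n}\in[-\infty,+\infty].
\]
Divide $t_n$ by its largest modulus on a fixed basis of $A$. The $\omega$-limit is a nonzero homomorphism $t:A\to\C$, and $r$ is constant on $A\sm\ker t$. If $\ker t$ is nontrivial, then $A$ has rank two and $\ker t$ is a cyclic direct factor. In this case $r$ is also constant on $\ker t\sm\{1\}$, with a value at least as large. On every segment of $T_\omega$ parametrized by arclength, $h$ has the form
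\begin{equation}\label{eq-V}
s\mapsto |s-s_0|+\text{constant}.
\end{equation}

\noindent\textit{Case 2}: The group $A=\langle a\rangle$ is loxodromic for $\omega$-almost every $n$.

Let $\mu_n$ be the complex length of $\rho_n(a)$, so that $\mathrm{Re}\,\mu_n=o(\lambda_n)$, and let $\delta_n$ be the distance to its axis. The displacement $d$ of $\rho_n(a^m)$ satisfies
\begin{equation}\label{eq-displacement}
\sinh^2(d/2)=\sinh^2(m\,\mathrm{Re}\,\mu_n/2)+|\sinh(m\mu_n/2)|^2\sinh^2\delta_n .
\end{equation}
For $m\neq 0$, it follows that $a^m$ fixes $x$ if and only if
\[
\lim_\omega\frac{\delta_n(x_n)+\log|\sinh(m\mu_n/2)|}{\lambda_n}\le 0 .
\]
So its fixed set is a sublevel set of $h(x):=\lim_\omega(\delta_n(x_n)-\delta_n(o_n))/\lambda_n$. Let $L\subseteq T_\omega$ be the limit of the axes. Either $L$ is a line and $h-d(\cdot,L)$ is constant, or $L$ is empty and $h$ is a Busemann function. In both cases $h$ has the form \eqref{eq-V} on segments that miss $L$.

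Let $\zeta:=\lim_\omega e^{\mu_n}\in\C\cup\{\infty\}$. If $\zeta^m\neq1$, then the fixed set of $a^m$ is $L$. If $\zeta$ is not a root of unity, we put $B:=A$ and $R:=0$. If $\zeta$ is a root of unity of order $q$, we put $B:=\langle a^q\rangle$ and $R:=-\lim_\omega\lambda_n^{-1}\log|\sinh(q\mu_n/2)|$. Then $\lim_\omega\tr^2\rho_n(a^q)=4$. Since $|\sinh(kq\mu_n/2)|/|\sinh(q\mu_n/2)|$ has $\omega$-limit $|k|$, all nontrivial elements of $B$ have the same fixed set.

\medskip
In both cases, $A$ has at most one nontrivial proper subgroup which is an arc stabilizer. So Proposition \ref{edges} applies to $T$, and we can now intersect the fixed sets with $T$.

Assume that we are in Case 2 and that $I:=L\cap T$ is nonempty. This is a closed subset of the finite tree $\Fix(A)$, so it is a compact segment. Every point of $T$ projects to $L$ inside $I$. Hence the nontrivial elements of $B$ fix $\Nb_R(I)$, and the elements of $A\sm B$ fix $I$. The number $R$ is finite because $C_A$ is bounded.

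In the remaining situations, $h$ has the form \eqref{eq-V} on all segments of $T$, and in Case 2 we have $\zeta=1$, because $a$ fixes a point of $T$. The nonempty sublevel set $\Fix(A)$ of $h_{|T}$ is compact, so $h_{|T}$ attains its minimum at some point $p$. By \eqref{eq-V}, we have $h=h(p)+d(p,\cdot)$ on $T$. All fixed sets are then balls centred at $p$, as required by Definition \ref{de-tubular}.

Finally, if $A$ is thick, then either we are in Case 1, or $\zeta$ has finite order $q$ and the thick element is $a^{\pm q}$. This proves the assertion about traces.
\end{proof}

\subsection{Pages and the drilled group}\label{sec-pages}

Let $T$ be tubular. The \emph{open tube} of a thick subgroup $A$ is the set $\{d(\cdot,I)<R\}$. Open tubes are pairwise disjoint. We call the components of the complement of their union the \emph{pages} of $T$. If there is no thick subgroup, the only page is $T$. By Proposition \ref{edges}, the open tubes and the pages are the vertices of a bipartite simplicial tree with no proper invariant subtree, the \emph{page tree}. Its edges at the tube of $A$ are the points at distance $R$ from $I$, and their stabilizer is $B$.

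Let $G$ be the stabilizer of a page. It is finitely generated, because the edge groups are. An element of $A$ that preserves an adjacent page fixes their common edge. So the incident edge groups are maximal abelian in $G$. Distinct edges at the page lead to distinct tubes, so their groups intersect trivially, and edges in distinct $G$-orbits have nonconjugate groups in $G$. As the page tree has no terminal vertex, $G$ is nonabelian. We say that the page is \emph{pared} if $G$, together with generators of representatives of the incident edge groups, is pared.

The \emph{drilled group} $\widehat\Gamma$ is obtained from this splitting of $\Gamma$ by replacing each thick vertex group $A=\langle a\rangle$, with thick element $b=a^q$, by $\widehat A:=\langle b\rangle\times\langle c\rangle\cong\Z^2$. Given an integer $j$ for each thick vertex, we define an epimorphism $\widehat\Gamma\to\Gamma$ by sending $c$ to $a^{1-qj}$ and leaving the rest of the graph of groups unchanged. It sends $cb^j$ to $a$, and its kernel is normally generated by the primitive elements
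\begin{equation}\label{eq-slope}
c^q\,b^{qj-1}\in\widehat A .
\end{equation}

\begin{prop}\label{pages}
For every tubular tree $T$, the following are equivalent.
\begin{enumerate}
\item The thick elements are represented by disjoint simple closed curves in the boundary of a hyperbolizable $3$-manifold with fundamental group $\Gamma$.
\item Every page of $T$ is pared.
\end{enumerate}
In this case $\widehat\Gamma$ is the fundamental group of a manifold $\widehat M$ satisfying the hypotheses of Theorem \ref{filling}, and each $\widehat A$ is the group of a boundary torus.
\end{prop}

\begin{proof}
The first assertion implies the second by Lemma \ref{core}, applied to the stabilizers of the pages.

Assume that the pages are pared, and choose a corresponding manifold for each orbit of pages. For each thick vertex of the quotient of the page tree, take a product $\mathbb{T}^2\times[0,1]$ with group $\widehat A$. In $\mathbb{T}^2\times\{1\}$, choose disjoint annuli with core $b$, one for each incident edge. Glue these to the annuli of the pages by orientation-reversing homeomorphisms inducing the edge identifications. We get a compact orientable irreducible manifold $\widehat M$ with group $\widehat\Gamma$, and $\chi(\widehat M)=\chi(\Gamma)<0$. In the Bass--Serre tree of $\widehat\Gamma$, segments of length $3$ have trivial stabilizer. So every subgroup isomorphic to $\Z^2$ is elliptic, and hence conjugate into a boundary torus.

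Now fill the tori $\mathbb{T}^2\times\{0\}$ along the slopes \eqref{eq-slope}, with all $j$ large. The resulting manifold has group $\Gamma$, and it is hyperbolizable by Theorem \ref{filling}. The thick elements are represented by curves in the tori $\mathbb{T}^2\times\{1\}$ which miss the gluing annuli.
\end{proof}

\subsection{A few examples}

We illustrate Theorem \ref{main} before proving it. The examples are not used in its proof.

\begin{ex}\label{ex-very-small}
Assume that arc stabilizers of $T$ are trivial or are cyclic maximal abelian subgroups, that tripod stabilizers are trivial, and that subgroups isomorphic to $\Z^2$ are elliptic. By Proposition \ref{edges}, each cylinder $C_A$ is a compact segment fixed by $A$. So $T$ is tubular and has no thick element, hence it is a limit tree. For $\Gamma=F_N$, these are exactly the trees in $\overline{CV_N}$.
\end{ex}

\begin{ex}\label{ex-powers}
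Write $F_N=\langle a\rangle\ast F_{N-1}$. For $q\ge2$, the Bass--Serre tree of $\langle a\rangle\ast_{\langle a^q\rangle}(\langle a^q\rangle\ast F_{N-1})$ is tubular. Its thick element $a^q$ is a simple curve on the boundary of a solid torus. So it is a limit tree, although it is not very small. On the other hand, the Bass--Serre tree of
\[
\langle a\rangle\ast_{\langle a^2\rangle}\langle a^2\rangle\ast_{\langle a^4\rangle}(\langle a^4\rangle\ast F_{N-1})
\]
is small but not tubular, since $a$, $a^2$ and $a^4$ have three different fixed sets.
\end{ex}

\begin{ex}\label{ex-book}
Glue $k\ge3$ one-holed tori along their boundary circle $a$. The resulting group is that of a book of $I$-bundles, which is hyperbolizable, has incompressible boundary, and carries $a$ as a simple curve on its boundary. It splits as a star of groups with centre $\langle a\rangle$. Give lengths $0<l_1\le\dots\le l_k$ to the edges. Then $\Fix(a)$ is a star with legs of these lengths. It has the form $\Nb_R(I)$ if and only if it contains a segment $I$ from which all its leaves are at distance $R$. At least $k-2$ of the legs meet $I$ at most in the centre. These must have the same length, and the other legs must be longer. Conversely, if $l_1=\dots=l_{k-2}$, one finds such a segment in the two longest legs. So the tree is a limit tree if and only if $l_1=\dots=l_{k-2}$.
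\end{ex}

\begin{ex}\label{ex-BS}
Let $w\in\langle x,y\rangle$ generate a maximal cyclic subgroup. The group $F_4=\langle x,y,s,t\rangle$ splits as a star with centre $\langle w\rangle$ and leaves $\langle x,y\rangle$, $\langle w,s\rangle$ and $\langle w,t\rangle$. The Bass--Serre tree is tubular, with thick element $w$. It is a limit tree for $w=[x,y]$, but not for $w=xy^2x^{-1}y^{-3}$. Indeed, if the latter were a simple curve on the boundary of a $3$-manifold with group $F_4$, then attaching a $2$-handle would give a $3$-manifold with group $BS(2,3)\ast F_2$. This is impossible by \cite[Chapter VI]{JS79}.
\end{ex}

\section{Almost parabolic elements}\label{sec-parabolic}

In this section we prove Theorem \ref{parabolic}. As in \cite[Section 3]{AL12}, the area estimate needs a bound on the coefficients of relative cycles.

\begin{lemma}\label{matrix}
For every $t$ there is $C(t)$ with the following property. Consider an integer matrix whose columns have $\ell^1$-norm at most $3$, with equality for at most $t$ of them. Then its rational kernel is spanned by integer vectors whose entries have modulus at most $C(t)$.
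\end{lemma}

\begin{proof}
The kernel is spanned by its nonzero vectors of minimal support. Let $z$ be one of them, with a support of cardinality $p$. Keep the corresponding columns, which have rank $p-1$, and keep $p-1$ independent rows. Each of these rows has at least two nonzero entries, and the sum of their norms is at most $2p+t$. So the number $s$ of rows of norm at least $3$ is at most $t+2$, and the sum of their norms is at most $3(t+2)$. The other rows are equations $z_j=\pm z_k$. Using them to eliminate $p-1-s$ unknowns, we get $s$ independent equations in $s+1$ unknowns, of total norm at most $3(t+2)$. There are finitely many such systems, so a nonzero multiple of $z$ is an integer vector bounded in terms of $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parabolic}]
Fix a finite $2$-dimensional $\Delta$-complex $K$ with group $\Gamma$ which contains the following pairwise disjoint subcomplexes: for each $i$, a loop $e_i$ made of one edge and representing $b_i$, and a torus for each conjugacy class of maximal abelian subgroups of rank two. Let $t$ be the number of triangles of $K$. Fix $\epsilon_0<1$ smaller than the Margulis constant.

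Let $\rho$ be as in the statement, and let $M:=\Hy^3/\rho(\Gamma)$. If $\rho(b_i)$ is loxodromic, let $R_i$ be the distance from its axis at which its displacement is $\epsilon_0$. By \eqref{eq-displacement}, the numbers $R_i$ are as large as we wish if $\epsilon$ is small. The tubes of radii $R_i$ are embedded in $M$, pairwise disjoint, and disjoint from the cusps of the $\epsilon_0$-thin part.

We define a map $f:K\to M$ inducing $\rho$, by choosing equivariantly the images of the vertices of the universal cover. If $\rho(b_i)$ is loxodromic, the vertices of the $b_i$-invariant lift of $e_i$ are sent at distance $R_i-1$ from the axis. The vertices of the lifts of the other loops and of the tori are sent into the corresponding thin horoballs. The remaining vertices are sent anywhere. We extend to simplices by taking normalized linear combinations in the hyperboloid model. Then every triangle has area at most $\pi$, and the preimage of a convex set in a simplex is convex.

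\medskip
\noindent\textit{Step 1}: The complex does not wind around the tubes.

Fix $i$ such that $\rho(b_i)$ is loxodromic. Let $f':K'\to V$ be the lift of $f$ to the covers with group $\langle b_i\rangle$. Let $U\subseteq V$ be the closed tube of radius $r\in(R_i-4,R_i-3)$, and let $L:=f'^{-1}(U)$. The set $L$ projects injectively to $K$. It meets finitely many simplices, each in a convex set. For generic $r$, it meets the interior of every triangle that it meets. Let $K''$ be the union of the closed simplices of $K'$ that miss $L$. It contains the closed lift $e'$ of $e_i$ which generates $\pi_1(K')$.

The relative cellular $2$-cycles of $(K',K'')$ form the kernel of a matrix whose columns and rows are indexed by the triangles and edges that meet $L$. The norm of a column is at most the number of sides of the triangle that meet $L$. Two disjoint compact convex subsets of a triangle cannot both meet all three sides, since a line separating them leaves a whole side in one closed half-plane. So at most one triangle of $K'$ above each triangle of $K$ has three sides meeting $L$. By Lemma \ref{matrix}, the relative cycles are rationally spanned by cycles $z$ with coefficients bounded by $C(t)$.

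Let $\deg z\in H_2(V,V\sm U)\cong\Z$ be the image of $z$. In cylindrical coordinates around the axis, with radius $s$ and angle $\vartheta$, consider the form $\eta=\varphi(s)\sinh s\,ds\wedge d\vartheta$, where $0\le\varphi\le1$ is smooth, equal to $1$ on $[0,r-1]$ and supported in $[0,r)$. It descends to a closed form on $V$, of norm at most $1$. Integrating it over $f'(z)$ gives
\[
2\pi(\cosh(r-1)-1)\,|\deg z|\le \pi t\,C(t).
\]
We choose $\epsilon$ small enough that this forces $\deg z=0$. Then all relative cycles have degree $0$.

Let $\gamma$ be a loop in $K'\sm L$. In each triangle that meets $L$, push $\gamma$ radially away from a point of $L$ interior to the triangle. Then push it out of the edges that meet $L$. By convexity, this homotopy avoids $L$, and it ends in $K''$. The resulting loop is homologous in $K'$ to a multiple $ke'$, so their difference bounds a relative cycle. This cycle has degree $0$. Therefore $f'(\gamma)$ is homologous to $kf'(e')$ in $V\sm U$.

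\medskip
\noindent\textit{Step 2}: Pushing the complex off the tubes.

The loop $f'(e')$ is a longitude. So we can identify $V$ with $S^1\times\R^2$, the tubes being products with round discs, in such a way that the angular coordinate $\theta$ of $\R^2$ has degree $0$ on $f'(e')$. By Step 1, the map $\theta\circ f'$ lifts to a real function on $K'\sm L$. Let $U_i^+$ be the tube of radius $R_i-2$, which we view both in $V$ and in $M$. By Tietze's theorem, the restriction of this function to $f^{-1}(\partial U_i^+)$ extends to $f^{-1}(U_i^+)$. We redefine $f$ on $f^{-1}(U_i^+)$, with values in $\partial U_i^+$, by keeping its $S^1$-coordinate and using the extension as angular coordinate. The new map is homotopic to $f$.

Doing this for all loxodromic $b_i$, we get a map $f_1$ homotopic to $f$. It takes its values in the manifold $X$ obtained from $M$ by removing the interiors of the tubes $U_i^+$ and of small cusp neighbourhoods. The manifold $X$ is irreducible, since no tube or cusp is contained in a ball. Its boundary consists of annuli and tori, which are incompressible because $X$ is not a solid torus. As $f$ induces an isomorphism of fundamental groups, $f_1$ embeds $\Gamma$ in $\pi_1(X)$. The loops $e_i$ and the tori of $K$ have not been moved, so they are mapped into collars of components of $\partial X$. Lemma \ref{core} concludes the proof.
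\end{proof}

\section{The case of simplicial trees}\label{sec-simplicial}

\begin{prop}\label{simplicial}
Let $T$ be a simplicial tubular tree whose pages are pared. Then there are discrete faithful representations $\rho_n$ of $\Gamma$ such that $\ell(\rho_n(g))/n\to\|g\|_T$ for all $g\in\Gamma$. If $\Gamma$ is free, they can be chosen to be Schottky.
\end{prop}

\subsection{Pieces and joints}

A \emph{piece} of $T$ is a nondegenerate cylinder or an edge with trivial stabilizer. The pieces cover $T$, and two of them meet in at most one point. A \emph{joint} is a point that belongs to at least two pieces. If a cylinder has radius $R>0$, its joints are the points at distance $R$ from $I$. Pieces and joints are the vertices of a bipartite simplicial tree $S$, and we let $\mathcal{G}$ be the quotient graph of groups. The page tree is obtained from $S$ by collapsing the edges which are not adjacent to a thick cylinder. So $\widehat\Gamma$ is also obtained from $\mathcal{G}$ by replacing the thick vertex groups.

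Lifting a maximal subtree of $\mathcal{G}$, we choose representatives of the orbits of pieces and joints. Let $C$ be one of the chosen pieces, and let $A_C$ be its setwise stabilizer. Each edge $e$ of $\mathcal{G}$ at $C$ is represented by a joint $y_e\in C$. Its group is the stabilizer $E_e$ of $y_e$ in $A_C$, and its stable letter $t_e$ sends $y_e$ to the chosen joint in its orbit. An element $g$ which is hyperbolic in $S$ is conjugate to a cyclically reduced product
\begin{equation}\label{eq-word}
\alpha_1h_1\cdots\alpha_kh_k,\qquad \alpha_i\in A_{C_i},\qquad h_i=t_{e'_i}^{-1}g_i\,t_{e_{i+1}} .
\end{equation}
Here indices are taken modulo $k$, the edges $e_i,e'_i$ are incident to $C_i$, and $g_i$ stabilizes a chosen joint. Being reduced means that $y_{e_i}\ne\alpha_iy_{e'_i}$ and $h_iC_{i+1}\ne C_i$. We then have
\begin{equation}\label{eq-length}
\|g\|_T=\sum_{i=1}^k d(y_{e_i},\alpha_iy_{e'_i}).
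\end{equation}

Let $F$ be the free group with one generator $z_C$ for each chosen piece $C$ with trivial stabilizer. Put $A'_C:=\langle z_C\rangle$ for these pieces, and $A'_C:=A_C$ for the others. Let $\widehat A_C\le\widehat\Gamma\ast F$ be the group $\widehat A$ of Section \ref{sec-pages} if $A_C$ is thick, and $A'_C$ otherwise.

Attach $1$-handles to a boundary component of genus at least two of the manifold given by Proposition \ref{pages}. We get a manifold with group $\widehat\Gamma\ast F$, to which we apply Theorem \ref{filling}. For a thick subgroup of radius $R$, we use the slope \eqref{eq-slope} with
\[
j=j_n:=\lceil e^{nR}\rceil .
\]
We obtain representations $\widehat\beta_n\to\widehat\beta_\infty$ of $\widehat\Gamma\ast F$, where $\widehat\beta_\infty$ is discrete and faithful. For large $n$, the representation $\widehat\beta_n$ is the composition of the filling map $\pi_n:\widehat\Gamma\ast F\to\Gamma\ast F$ with a discrete faithful representation $\beta_n$. Notice that $\pi_n(\widehat A_C)=A'_C$. If there is no thick subgroup, the sequence is constant.

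\subsection{Placing the joints}

We denote by $|P|$ the operator norm of a lift of $P\in\PSL$ to $\mathrm{SL}_2(\C)$. We write $x_n\asymp y_n$ if the ratio stays between two positive constants for large $n$.

\begin{lemma}\label{placing}
Let $C$ be a chosen piece. There are elements $p_{e,n}\in A'_C$ for the edges $e$ at $C$, and injective endomorphisms $\theta_n$ of $A_C$, such that
\begin{itemize}
\item for all $e$, the map $\theta_n$ is the identity on $E_e$, and $\theta_n^{-1}(E_e)=E_e$, and
\item for all $e,e'$ and all $\alpha\in A_C$ with $y_e\ne\alpha y_{e'}$, we have
\[
\frac2n\log\big|\beta_n\big(p_{e,n}^{-1}\,\theta_n(\alpha)\,p_{e',n}\big)\big|\longrightarrow d(y_e,\alpha y_{e'}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
We take $\theta_n=\mathrm{id}$ in the first two cases.

\medskip
\noindent\textit{Case 1}: The group $A_C$ is trivial, or cyclic and not thick.

Then $C$ is a segment fixed by $A_C$, and we choose an isometric embedding $s:C\to\R$. Let $z$ generate $\widehat A_C$. Its image in $\Gamma\ast F$ is conjugate neither into a thick subgroup nor into a subgroup of rank two. So $z$ is not conjugate into a boundary torus, and $\ell_\infty:=\ell(\widehat\beta_\infty(z))$ is positive. We have $2\log|\widehat\beta_n(z)^m|=|m|\,\ell(\widehat\beta_n(z))+O(1)$, uniformly in $m$ and large $n$. We take $p_{e,n}:=z^{\lfloor ns(y_e)/\ell_\infty\rfloor}$.

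\medskip
\noindent\textit{Case 2}: The group $A_C=\langle a\rangle$ is thick, with thick element $b=a^q$.

Let $w_n:\widehat A_C\to\C$ be given by Theorem \ref{filling}, and let $u_n:=w_n(b)$. Let $X_n$ be the traceless part of the lift of $\widehat\beta_n(b)$ with trace $2\cosh(u_n/2)$. It converges to a nonzero nilpotent matrix $X$. By simultaneous diagonalization, every $x\in\widehat A_C$ satisfies
\begin{equation}\label{eq-matrix}
\widehat\beta_n(x)=\pm\Big(\cosh(w_n(x)/2)\,\mathrm{Id}+\frac{\sinh(w_n(x)/2)}{\sinh(u_n/2)}\,X_n\Big).
\end{equation}
Taking $x=c$ shows that $w_n(c)/u_n$ converges to the number $\tau$ such that $\widehat\beta_\infty(c)=\pm(\mathrm{Id}+\tau X)$. As $\widehat\beta_\infty$ is discrete and faithful, $\tau$ is not real. Hence every point of $\C$ lies within $O(|u_n|)$ of $w_n(\widehat A_C)$. The surgery equation $qw_n(c)+(qj_n-1)u_n=2\pi i$ gives
\begin{equation}\label{eq-core}
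|u_n|\asymp e^{-nR},\qquad w_n(cb^{j_n})=\frac{2\pi i+u_n}{q},
\end{equation}
and we recall that $\pi_n(cb^{j_n})=a$.

Subdivide the finite tree $C=\Nb_R(I)$ so that $I$ is a subcomplex, and orient the edges outside $I$ away from $I$. For such an edge $f$, let $\delta(f)<R$ be the distance from its origin to $I$. Choose real labels $\kappa(f)$ such that edges with the same origin have distinct labels modulo $2\pi$, and
\[
\kappa(af)\equiv\kappa(f)+2\pi/q \pmod{2\pi}\ \text{ if }\delta(f)=0,\qquad \kappa(af)=\kappa(f)\ \text{ otherwise}.
\]
This is possible because $A_C/B$ acts freely on $C\sm I$. Choose an isometric embedding of $I$ in $\R$. For a joint $y\in C$, let $s(y)$ be the coordinate of its projection to $I$, and put
\[
W_n(y):=ns(y)+i\sum_f\kappa(f)\,e^{-n\delta(f)},
\]
the sum being over the edges of the path from $I$ to $y$. Then $W_n(ay)\equiv W_n(y)+2\pi i/q$ modulo $2\pi i$.

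Let $y\ne y'$ be joints of $C$, and let $\xi_n\equiv W_n(y')-W_n(y)+O(|u_n|)$ modulo $2\pi i$. If $s(y)\ne s(y')$, then $|\sinh(\xi_n/2)|\asymp e^{n|s(y)-s(y')|/2}$, and $d(y,y')=|s(y)-s(y')|+2R$. Otherwise, the paths from $I$ to $y$ and $y'$ diverge at some distance $\delta<R$ from $I$. Then $|\sinh(\xi_n/2)|\asymp e^{-n\delta}$, and $d(y,y')=2(R-\delta)$. In both situations,
\begin{equation}\label{eq-sinh}
\frac{|\sinh(\xi_n/2)|}{|u_n|}\asymp e^{n\,d(y,y')/2}.
\end{equation}

Let $p_{e,n}$ be the $\pi_n$-image of an element of $\widehat A_C$ whose complex length is within $O(|u_n|)$ of $W_n(y_e)$. By \eqref{eq-core}, the element $p_{e,n}^{-1}\alpha p_{e',n}$ has a preimage in $\widehat A_C$ with complex length $W_n(\alpha y_{e'})-W_n(y_e)+O(|u_n|)$ modulo $2\pi i$. The second term of \eqref{eq-matrix} then dominates the first, and \eqref{eq-sinh} gives the result.

\medskip
\noindent\textit{Case 3}: The group $A_C=B\times\langle a\rangle$ has rank two.

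Subdivide $C$ so that the point $I$ and the points at distance $R_0$ from it are vertices. Orient the edges and define $\delta(f)$ as in Case 2. The group $\langle a\rangle$ fixes $\Nb_{R_0}(I)$ and acts freely on the rest of $C$, with finitely many orbits of edges. So we can choose an integer $D\ge1$ and integer labels $\kappa(f)$, distinct on edges with the same origin, such that
\[
\kappa(af)=\kappa(f)+D\ \text{ if }\delta(f)=R_0,\qquad\kappa(af)=\kappa(f)\ \text{ otherwise}.
\]
For a joint $y\in C$, put $W_n(y):=\sum_f\kappa(f)\lceil e^{n(R-\delta(f))}\rceil$, where the sum is over the path from $I$ to $y$. Distinct joints satisfy $|W_n(y')-W_n(y)|\asymp e^{n\,d(y,y')/2}$.

If $R_0=R$, the edge groups are equal to $A_C$, and we take $\theta_n=\mathrm{id}$. If $R_0<R$, the edge groups are equal to $B$, and $W_n(ay)=W_n(y)+k_n$ with $k_n:=D\lceil e^{n(R-R_0)}\rceil$. We then let $\theta_n$ be the identity on $B$ and send $a$ to $a^{k_n}$. In both situations we take $p_{e,n}:=a^{W_n(y_e)}$. The element $p_{e,n}^{-1}\theta_n(\alpha)p_{e',n}$ is the product of a fixed element of $A_C$ with $a^{m_n}$, where $m_n=W_n(\alpha y_{e'})-W_n(y_e)$. The parabolic elements $\beta_n(a)$ converge to a parabolic element, so $|\beta_n(a)^{m_n}|\asymp|m_n|$. The result follows.
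\end{proof}

\subsection{Computing the limit}

\begin{proof}[Proof of Proposition \ref{simplicial}]
View $\Gamma$ as the group of loops of $\mathcal{G}$ based at a joint. Such a loop is a product of elements of joint groups and of syllables $t_e\alpha t_{e'}^{-1}$ with $\alpha\in A_C$. Define $\Phi_n:\Gamma\to\Gamma\ast F$ by keeping the former and substituting
\[
t_e\,\alpha\,t_{e'}^{-1}\longmapsto t_e\,p_{e,n}^{-1}\,\theta_n(\alpha)\,p_{e',n}\,t_{e'}^{-1}.
\]
This respects the relations of $\mathcal{G}$, because $p_{e,n}$ centralizes $E_e$ and $\theta_n$ is the identity on $E_e$. Since $\theta_n^{-1}(E_e)=E_e$, the composition of $\Phi_n$ with the retraction $\Gamma\ast F\to\Gamma$ sends reduced loops to reduced loops. So $\Phi_n$ is injective, and $\rho_n:=\beta_n\circ\Phi_n$ is discrete and faithful. If $\Gamma$ is free, then $\beta_n$ is convex cocompact with free image, so it is Schottky, and so is $\rho_n$.

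If $g$ fixes a joint, then $\rho_n(g)$ converges up to conjugacy. If $g$ preserves a piece, then either a nontrivial power of $g$ fixes a joint, or $\rho_n(g)$ is parabolic. In these cases $\ell(\rho_n(g))$ is bounded and $\|g\|_T=0$.

Otherwise, write $g$ as in \eqref{eq-word}. Then $\rho_n(g)$ is conjugate to $P_{1,n}H_{1,n}\cdots P_{k,n}H_{k,n}$, where
\[
P_{i,n}:=\beta_n\big(p_{e_i,n}^{-1}\theta_n(\alpha_i)p_{e'_i,n}\big)\in\widehat\beta_n(\widehat A_{C_i}),\qquad H_{i,n}:=\widehat\beta_n(h_i),
\]
and the words $h_i$ are now read in $\widehat\Gamma$. We choose lifts to $\mathrm{SL}_2(\C)$ so that $H_{i,n}$ converges to a lift $H_i$ of $\widehat\beta_\infty(h_i)$. By Lemma \ref{placing}, the norms $|P_{i,n}|$ tend to infinity. Consider any subsequence along which each $P_{i,n}/|P_{i,n}|$ converges. The limit $Q_i$ has rank one and commutes up to sign with $\widehat\beta_\infty(\widehat A_{C_i})$. So its kernel and its image are fixed points of this group in $\mathbb{P}^1(\C)$.

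The groups $A'_{C_i}$ and $h_iA'_{C_{i+1}}h_i^{-1}$ do not commute in $\Gamma\ast F$. Indeed, if both pieces are cylinders, they are distinct maximal abelian subgroups of $\Gamma$. Otherwise one of them is generated by a conjugate of a basis element of $F$, and commutation would force $C_i=C_{i+1}$ and $h_i=1$, contradicting $h_iC_{i+1}\ne C_i$. It follows that $\widehat A_{C_i}$ and $h_i\widehat A_{C_{i+1}}h_i^{-1}$ do not commute. Their images under $\widehat\beta_\infty$ therefore have no common fixed point, so $H_i(\mathrm{im}\,Q_{i+1})\ne\ker Q_i$ for all $i$. For matrices $Q_i$ of rank one, this says exactly that $\tr(Q_1H_1\cdots Q_kH_k)\ne0$.

As the subsequence was arbitrary, we get $|\tr\,\rho_n(g)|\asymp\prod_i|P_{i,n}|$. Hence
\[
\ell(\rho_n(g))=\sum_{i=1}^k2\log|P_{i,n}|+O(1),
\]
and we conclude by Lemma \ref{placing} and \eqref{eq-length}.
\end{proof}

\section{Approximations of tubular trees}\label{sec-approx}

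To prove Theorem \ref{approx}, we keep the cylinders and approximate the parts of the tree that lie between them.

\subsection{Trees with trivial arc stabilizers}

A \emph{graph of actions} is obtained from an action on a simplicial tree, its \emph{skeleton}, by replacing each vertex with an $\R$-tree and gluing adjacent trees along attaching points, see \cite{Lev94,Gui08}. A \emph{morphism} of $\R$-trees is a map for which every arc is a finite union of isometrically embedded subarcs.

\begin{theo}[Levitt--Paulin \cite{LP97}, Guirardel {\cite[Section 7]{Gui98}}]\label{rips}
Let $G$ be a torsion-free finitely presented group, and let $Y$ be a minimal $G$-tree with trivial arc stabilizers. Then $Y$ is a limit of $G$-trees $Y'$ that admit an equivariant morphism to $Y$, and that split as graphs of actions in which each nondegenerate vertex tree is
\begin{itemize}
\item a segment with trivial stabilizer, or
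\item a line on which a free abelian group acts with dense orbits, or
\item dual to an arational measured foliation on a compact surface.
\end{itemize}
\end{theo}

This statement combines three results. By \cite{LP97}, the tree $Y$ is a strong limit of geometric $G$-trees. These map to $Y$ by morphisms, so they have trivial arc stabilizers. By the Rips machine, they split into components of the above types and exotic components, see \cite[Propositions 1.25 and A.6]{Gui08}. Finally, Guirardel removes the exotic components by narrowing bands by arbitrarily small amounts. The inclusion of the narrowed band complex induces the required morphism. Horbez uses this feature of the construction to build Lipschitz approximations of actions of free groups \cite[Section 3.2]{Hor16}.

\begin{lemma}\label{trivial-arcs}
Let $G$ and $Y$ be as in Theorem \ref{rips}, and assume that every subgroup isomorphic to $\Z^2$ is elliptic in $Y$. Then $Y$ is a limit of simplicial $G$-trees with trivial or cyclic arc stabilizers, in which
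\begin{itemize}
\item every subgroup isomorphic to $\Z^2$ is elliptic, and
\item if $g\ne1$ fixes an arc, then its centralizer is cyclic, and all nontrivial elements of this centralizer have the same fixed set, which is a compact segment.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f:Y'\to Y$ be given by Theorem \ref{rips}. The tree $Y'$ has trivial arc stabilizers. If a subgroup $A\cong\Z^2$ were not elliptic in $Y'$, it would act faithfully by translations on a line, and hence with dense orbits. If $p\in Y$ is fixed by $A$, the continuous invariant function $d(p,f(\cdot))$ would be constant on this line. This is impossible for a morphism. So these subgroups are elliptic, and there is no vertex tree of the second type.

An arational measured foliation on a surface $\Sigma$ is a limit of weighted two-sided simple closed curves which are nonperipheral and are not proper powers. This is due to Thurston for orientable surfaces, and to Erlandsson, Gendulphe, Pasquinelli and Souto in general \cite[Theorem 1.2]{EGPS23}. (The exceptional surfaces which they exclude carry no arational foliation.) The dual trees of these curves converge to that of the foliation, hence they also converge in the equivariant Gromov topology \cite{Pau89}. So we can approximate the attaching points. An attaching point with nontrivial stabilizer is fixed by a boundary subgroup, and it is approximated by the unique fixed point of this subgroup, because $d(x,gx)=2d(x,\Fix(g))$ for elliptic $g$. Substituting these trees in the graph of actions, we approximate $Y'$ by simplicial trees.

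Subgroups which are elliptic in $Y'$ remain elliptic. A nontrivial element that fixes an arc is conjugate to a power of one of the curves $\gamma$. Such a power is nonperipheral, so it fixes a single vertex of the skeleton, and a single edge of the dual tree of $\gamma$. Its centralizer is therefore contained in $\pi_1(\Sigma)$, and is equal to $\langle\gamma\rangle$. This gives the second property.
\end{proof}

\subsection{Keeping the cylinders}

\begin{proof}[Proof of Theorem \ref{approx}]
Let $T$ be tubular. If it has trivial arc stabilizers, we apply Lemma \ref{trivial-arcs} and pass to minimal subtrees. These are tubular and have no thick element.

Otherwise, remove the interiors of the edges with nontrivial stabilizer. By Proposition \ref{edges}, the remaining components have trivial arc stabilizers, and collapsing them gives a minimal simplicial tree $S$ with abelian edge groups. Let $Y$ be a nondegenerate component. Its stabilizer $G$ is finitely generated, hence finitely presented. Let $C_{A_1},\dots,C_{A_m}$ represent the $G$-orbits of nondegenerate cylinders that meet $Y$, and let $x_j$ be the point where $C_{A_j}$ meets $Y$. The groups $H_j:=A_j\cap G$ are pairwise nonconjugate maximal abelian subgroups of $G$, and $H_j$ fixes $x_j$. By minimality of $T$, the tree $Y$ is the convex hull of the $G$-orbits of the points $x_j$.

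To keep the groups $H_j$ elliptic, we enlarge $G$. Let $G^+$ be obtained by amalgamating $G$ with $H_j\times\Z$ over $H_j$ for every $j$. Let $Y^+$ be the corresponding graph of actions, in which $G$ acts on $Y$, and $H_j\times\Z$ acts on a point attached at $x_j$. The group $G^+$ is torsion-free and finitely presented, and $Y^+$ has trivial arc stabilizers. It is minimal, because every invariant subtree contains the unique fixed point $x_j$ of $H_j$. The splitting of $G^+$ is acylindrical, so every subgroup isomorphic to $\Z^2$ is conjugate into a vertex group, and is thus elliptic in $Y^+$.

Let $Y_k^+\to Y^+$ be given by Lemma \ref{trivial-arcs}. The group $H_j\times\Z$ is elliptic in $Y_k^+$. Its nontrivial elements have noncyclic centralizers, so they fix a single point $x_{j,k}$. Choose $h_j\in H_j\sm\{1\}$. For all $g\in G$, we have
\begin{equation}\label{eq-attach}
d(x_{i,k},gx_{j,k})=\tfrac12\|h_i\,gh_jg^{-1}\|_{Y_k^+}\longrightarrow\tfrac12\|h_i\,gh_jg^{-1}\|_{Y^+}=d(x_i,gx_j).
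\end{equation}
Let $Y_k\subseteq Y^+_k$ be the convex hull of the $G$-orbits of the points $x_{j,k}$. We define $T_k$ by equivariantly replacing each nondegenerate component $Y$ with $Y_k$, the edges of $C_{A_j}$ at $x_j$ being attached to $x_{j,k}$. This is a minimal small simplicial tree. If $x$ lies in one of the edges that we kept, then $d(x,gx)$ is a finite sum, read along a fixed path of $S$, of constant terms and of terms of the form \eqref{eq-attach}. So it converges to its value in $T$. As $\|g\|=\max\{0,d(x,g^2x)-d(x,gx)\}$, the trees $T_k$ converge to $T$.

It remains to examine the fixed sets in $T_k$. Let $A$ be a maximal abelian subgroup of $\Gamma$.

Assume that $A$ has a nondegenerate cylinder in $T$. A nontrivial element of $A$ can only preserve a component $Y$ which meets $C_A$, and it then fixes only the attaching point in $Y_k$. So the cylinder and the fixed sets are unchanged. If $R>0$, nothing has been attached at distance less than $R$ from $I$, so the fixed sets are still the neighbourhoods prescribed by Definition \ref{de-tubular}.

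Otherwise, no nontrivial element of $A$ fixes an edge of $S$. If $A$ has rank two or is elliptic in $T_k$, then it fixes a vertex of $S$, and the fixed sets of its nontrivial elements lie in the corresponding vertex tree. By Lemma \ref{trivial-arcs}, either they are all equal to one point, or $A$ is cyclic and they are all equal to one compact segment. In particular $A$ is not thick. Hence $T_k$ is tubular, with the same thick elements as $T$.
\end{proof}

\section{End of the proof}\label{sec-end}

\begin{proof}[Proof of Theorem \ref{main}]
Let $T$ be a limit tree. By Proposition \ref{limit-tubular}, it is tubular, and the squared traces of its thick elements have $\omega$-limit $4$. We apply Theorem \ref{parabolic} to the stabilizer of each page and its incident edge groups, using the restriction of a suitable $\rho_n$. This shows that the pages are pared, and Proposition \ref{pages} provides the manifold $M$.

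Conversely, assume that $T$ satisfies the second assertion. Theorem \ref{approx} gives simplicial tubular trees $T_k\to T$ with the same thick elements, so they satisfy this assertion for the same manifold $M$. Their pages are pared by Proposition \ref{pages}, so they are limit trees by Proposition \ref{simplicial}. Hence $T$ is a limit tree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{schottky}]
A hyperbolizable $3$-manifold with free fundamental group is a handlebody. When $\Gamma=F_N$, the representations built in Proposition \ref{simplicial} are Schottky, so the above proof shows that every limit tree is a limit of Schottky representations. The strict inclusions are given by Examples \ref{ex-very-small} and \ref{ex-powers}.
\end{proof}

\begin{rk}
The topological condition is sometimes automatic. Assume that $\Gamma=\pi_1(M)$, where $M$ is hyperbolizable with incompressible boundary, and that the core of every essential annulus in $M$ generates a maximal cyclic subgroup. Let $T$ be tubular. Stallings' transversality construction, applied to the page tree, gives disjoint essential annuli in $M$. By minimality, each thick element has a power which is conjugate to the core of one of them. This core is not a proper power, so it represents the thick element itself. For these groups, the limit trees are therefore exactly the tubular trees.
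\end{rk}

\end{document}
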